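\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MQ}{\mathcal{M}_k\otimes\Q}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DMe}{\mathrm{DM}^{\mathrm{eff}}}
\newcommand{\nd}{\smallskip\noindent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\LAlb}{LAlb}
\DeclareMathOperator{\Alb}{Alb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
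\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The remaining case of a conjecture of Deligne]{One-motives and the remaining case of a conjecture of Deligne}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne attached three families of one-motives to the cohomology of a complex variety and conjectured that they can be defined algebraically. Earlier work treats two of the families. We treat the remaining one, the largest one-motivic quotient of $H^n(V,\Z(n))$ for $n<\dim V$, and prove the whole conjecture, integrally and over every field of characteristic zero. A single construction, based on numerical equivalence, gives all three families and a fourth. In characteristic $p$ we find, for each degree and dimension, the exact hypothesis under which the first family injects into $\ell$-adic cohomology, and we show that the integral theorem does not extend.
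\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\nd {\bf Introduction.} In \cite[10.4.1]{D}, Deligne extracts three families of one-motives from the mixed Hodge structures of a complex variety and conjectures that each has a purely algebraic definition. Ramachandran \cite[Theorem 5.7]{R} proved this for the first family. This article proves the whole conjecture in characteristic zero (Theorem \ref{main}).

By \cite[10.1.3]{D}, a one-motive over $\C$ amounts to a torsion-free, graded-polarizable mixed Hodge structure of type
$$(*)\qquad\qquad \{(-1,-1),\ (-1,0),\ (0,-1),\ (0,0)\}.$$
For a complex variety $V$ of dimension $\le N$, the three families are:
\begin{itemize}
\item[$I$:] the largest substructure of type $(*)$ of $H^n(V,\Z(1))/{\rm torsion}$;
\item[$II_n$:] for $n\le N$, the largest torsion-free quotient of type $(*)$ of $H^n(V,\Z(n))$;
\item[$II_N$:] for $n\ge N$, the largest torsion-free quotient of type $(*)$ of $H^n(V,\Z(N))$.
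\end{itemize}

\begin{conj}\label{conj} {\rm (Deligne)} The one-motives $I$, $II_n$, $II_N$, and the maps between their $\ell$-adic and de Rham realizations and the cohomology of $V$, have algebraic definitions, functorial in $V$ and in the ground field.
\end{conj}

Deligne \cite[10.3]{D} settled the case of curves, and Barbieri-Viale and Srinivas \cite{BS} the degrees $1$ and $2N-1$. The family $I$ is constructed in \cite{R} and, up to isogeny, by Barbieri-Viale, Rosenschon and Saito \cite{BRS}. Barbieri-Viale and Kahn \cite{BK} obtain $I$ and $II_N$ up to isogeny from their derived Albanese functor on effective Voevodsky motives; Vologodsky \cite{Vo1,Vo2} gives an integral refinement. The case $II_n$ is explicitly left open in \cite[Introduction and \S15]{BK}. The difficulty is that the relevant motive $M(V)^*(n)$ is in general not effective when $n<\dim V$.

We prove somewhat more than the conjecture. The Hodge types of $H^n(V)$ lie in the square $[\max(0,n-N),\min(n,N)]^2$, and we treat both ends of its diagonal, in every degree and for relative cohomology. Namely, we construct algebraically
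\begin{itemize}
\item the largest torsion-free quotient of type $(*)$ of $H^n(V,V';\Z(j))$, for all $j\ge\min(n,N)$;
\item the largest substructure of type $(*)$ of $H^n(V,V';\Z(j))/{\rm torsion}$, for all $j\le 1+\max(0,n-N)$.
\end{itemize}
The second item, with $j=n-N+1>1$, is a fourth family. There are three steps.

\nd {\bf Step 1.} For a Voevodsky motive $M$, not necessarily effective, use numerical equivalence to define the \emph{image} of a morphism from $M$ to an isogeny one-motive. The largest such image, if there is one, is called $A(M)$ (Section \ref{constr}).

\nd {\bf Step 2.} Isolate a class of motives, called extremal, for which $A(M)$ exists and has the expected realizations (Sections \ref{extr} and \ref{real}). The inputs are the cellular filtrations of Beilinson and Nori, Lieberman's theorem on numerical equivalence, and the known effective case.

\nd {\bf Step 3.} Apply this to varieties, and fix the integral structure by \'etale cohomology as in \cite{R} (Section \ref{var}).

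\smallskip
Section \ref{charp} asks how much of \cite[Theorem 5.7]{R} survives in characteristic $p$. There the injectivity of the $\ell$-adic map for the family $I$ is known for $n\le2$, and in general under the Tate conjecture for divisors \cite[\S6]{R}, \cite[\S17]{BK}. We prove it unconditionally for $n>N$, and so in all degrees for surfaces. For $3\le n\le N$ we show that it is \emph{equivalent} to the equality of numerical and homological equivalence for one-cycles in dimension $\le N-n+3$ (Theorem \ref{ell}). That equality follows from the Tate conjecture; we do not prove it. Finally, the integral theorem, with injective $\ell$-adic and de Rham maps, fails in every positive characteristic (Theorem \ref{dR}). Section \ref{appl} gives applications.

\medskip
\begin{small}
\nd {\bf Notation.} A variety is a reduced separated scheme of finite type over a field $k$. A pair $(V,V')$ is a variety with a closed subvariety. A bar denotes base change to an algebraic closure $\bar k$. We write $\mathcal M_k$ for the category of one-motives $[B\to G]$ over $k$, and $\MQ$ for the abelian category of isogeny one-motives; its objects have finite length. Deligne's realizations are $T_\Z$, $T_\ell$, $\hat T=\prod_\ell T_\ell$ and $T_{DR}$. Cycles and motives have rational coefficients.

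In Sections \ref{prel}--\ref{real}, $k$ has characteristic zero and an embedding $\iota:\bar k\hookrightarrow\C$ is given. The definitions of Section \ref{constr} do not use $\iota$.
\end{small}

\section{Preliminaries}\label{prel}

\nd {\bf Realizations of one-motives.}

Let $\cR$ be the abelian category of systems $H$ consisting of a graded-polarizable mixed $\Q$-Hodge structure $H_B$, a $k$-vector space $H_{DR}$, $\ell$-adic representations $H_\ell$ of ${\rm Gal}(\bar k/k)$, and isomorphisms $H_{DR}\otimes_\iota\C\cong H_B\otimes\C$ and $H_\ell\cong H_B\otimes\Q_\ell$. The functor $H\mapsto H_B$ is exact and faithful. Deligne's realizations give an exact faithful functor $T:\MQ\to\cR$, which takes Cartier duality $L\mapsto L^\vee$ to $H\mapsto H^*(1)$ \cite[10.1, 10.2]{D}.

\begin{lem}\label{sub} Every subobject of $T(L)$ is $T(L')$ for a unique subobject $L'$ of $L$. The functor $T$ is fully faithful.
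\end{lem}

\begin{proof} Let $L=[B\xrightarrow{u}G]$ and $H\subset T(L)$. By \cite[10.1.3]{D}, $H_B$ is the realization of a subobject $[B'\to G']$ of $L_\C$, where $B'\subset B$ and $G'$ is a semi-abelian subvariety of $G_\C$. The spaces $T_\ell G'\otimes\Q$ and $B'\otimes\Q_\ell$ are the intersection of $H_\ell$ with $T_\ell G\otimes\Q$ and its image in $B\otimes\Q_\ell$. So they are Galois stable. Since $G'$ is the closure of its $\ell$-power torsion, it is defined over $k$. Replacing $B'$ by $B\cap(B'\otimes\Q)\cap u^{-1}(G')$, we obtain $L'$. Uniqueness holds because $T$ is exact and faithful. For fullness, apply the first assertion to the graph of a morphism.
\end{proof}

\begin{lem}\label{exact} A graded-polarizable mixed $\Q$-Hodge structure $H$ whose types $(a,b)$ satisfy $a,b\le0$ has a largest quotient $H_{(*)}$ of type $(*)$. On such structures, $H\mapsto H_{(*)}$ is exact.
\end{lem}

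\begin{proof} The pieces $Gr^W_0H$ and $Gr^W_{-1}H$ are of type $(*)$. By semisimplicity, $Gr^W_{-2}H$ is functorially the sum of its $\Q(1)$-isotypic part and a complement. Then $H_{(*)}$ is the quotient of $H$ by the preimage of this complement in $W_{-2}H$. Its graded pieces are exact functors of $H$.
\end{proof}

\begin{lem}\label{lattice} \cite[Lemma 5.6]{R} The functor $L\mapsto(L\otimes\Q,\hat TL)$ is an equivalence from $\mathcal M_k$ to the category of isogeny one-motives equipped with a Galois stable $\hat\Z$-lattice in their ad\`elic realization.\qed
\end{lem}

\nd {\bf Voevodsky motives.} \cite{V}

Let $\DM$ be the rigid triangulated category of geometric motives over $k$, and $\DMe$ the thick subcategory of effective ones. Chow motives form a full subcategory of $\DM$. Put $\LL=\Q(1)[2]$; for $Y$ smooth and projective of pure dimension $e$, the dual of $M(Y)$ is $M(Y)^*=M(Y)\otimes\LL^{-e}$. Every pair has an effective motive $M(V,V')$, defined by the sheaf $\Q_{tr}(V)/\Q_{tr}(V')$.

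Given a distinguished triangle $M'\to M\to M''$, we call $M$ an extension of $M''$ by $M'$. For a smooth divisor $Z$ in a smooth variety $U$, there is a triangle
\begin{equation}\label{gysin}
M(Z)(1)[1]\to M(U-Z)\to M(U).
\end{equation}
If $\tilde V\to V$ is proper and is an isomorphism outside a closed subset $S\subset V$ with preimage $\tilde S$, there is a triangle
\begin{equation}\label{blow}
M(\tilde V)\oplus M(S)\to M(V)\to M(\tilde S)[1].
\end{equation}

Huber's realization \cite{Hu}, made covariant by duality, gives a homological functor $H:\DM\to\cR$ which commutes with duals and Tate twists. Put $H_i(M)=H(M[-i])$. Then $H_i(M(V,V'))$ is the usual relative homology $H_i(V,V')$.

\begin{thm}\label{known} {\rm (i) \cite{O}, \cite[\S6]{BK}} The category $\MQ$ has cohomological dimension $\le1$. Regarding $[B\to G]$ as a complex of sheaves in degrees $0$ and $1$ defines a full embedding $\Tot:D^b(\MQ)\to\DMe$, which has a left adjoint $\LAlb$.

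{\rm (ii) \cite{Vo1,AB}} For $L\in\MQ$, there is a natural isomorphism $H(\Tot L)\cong T(L)$, and $H_i(\Tot L)=0$ for $i\ne0$.

{\rm (iii) \cite[\S15]{BK}, \cite[\S1.1]{Vo1}} Let $E$ be effective, and let $\Alb_i(E)$ be the $i$-th homology object of $\LAlb(E)$. The unit of the adjunction identifies $T(\Alb_iE)_B$ with the largest quotient of type $(*)$ of $H_i(E)_B$.\qed
\end{thm}

We omit $\Tot$ from the notation. Every isogeny one-motive is a quotient of the one-motive attached to $H_1$ of a smooth affine curve relative to a finite subset \cite{AB}. For these, (ii) is the classical isomorphism \cite[10.3]{D}, \cite{BS}. Thus the $\ell$-adic and de Rham components of (ii) are algebraic and do not involve $\iota$.

\nd {\bf Weight complexes.} \cite[\S\S2, 3, 6]{Bo1}

Bondarko's weight complex is a triangulated functor $t$ from $\DM$ to the bounded homotopy category of Chow motives. It is the identity on Chow motives and preserves effectivity. If $t(M)=(P^\bullet,d)$, a homological functor $F$ has a weight spectral sequence
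\begin{equation}\label{wss}
E_1^{a,b}=F(P^a[b])\Rightarrow F(M[a+b]),
\end{equation}
functorial in $F$, and in $M$ from $E_2$ on. For a Chow motive $P$, the Hodge structure $H_i(P)_B$ is pure of weight $-i$. So for $F=H(-)_B$ the sequence degenerates at $E_2$ and gives natural isomorphisms
\begin{equation}\label{gr}
Gr^W_{-i}H(M)_B\cong H^i\big(H_i(P^\bullet)_B\big).
\end{equation}

\nd {\bf Cycles and skeleta.}

\begin{thm}\label{lieb} {\rm (Lieberman \cite{L})} On a smooth projective variety in characteristic zero, numerical and homological equivalence agree for cycles of dimension $\le1$ and for cycles of codimension $\le2$.\qed
\end{thm}

\begin{thm}\label{basic} {\rm (Beilinson, Nori; \cite{N}, \cite[\S2.5]{HM})} Let $X$ be an affine variety of dimension $\le m$. Every closed subvariety of dimension $<m$ lies in a closed subvariety $Z$ of dimension $<m$ such that $H_q(X,Z)=0$ for $q\ne m$.\qed
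\end{thm}

Applying this for $m=\dim X,\dots,n+1$ in turn, one gets:

\begin{cor}\label{skel} In an affine variety $X$, every closed subvariety of dimension $\le n$ lies in a closed subvariety $Z$ of dimension $\le n$ such that $H_q(X,Z)=0$ for $q\le n$.\qed
\end{cor}

\section{Construction of $A(M)$}\label{constr}

\nd {\bf Numerically trivial morphisms.}

Motives modulo numerical equivalence form a semisimple abelian category \cite{J}. For $M\in\DM$, let $\nu^i(M)$ be the $i$-th cohomology object of the image of $t(M)$ in this category. A morphism $f$ in $\DM$ is \emph{numerically trivial} if $\nu^i(f)=0$ for all $i$.

\begin{lem}\label{tL} Let $L\in\MQ$. Then $t(L)$ is represented by a complex $Q^0\to Q^1\to Q^2$, where $Q^i$ has homology only in degree $i$ and is a direct summand of $M(C_i)\otimes\LL^{b_i}$. Here $C_i$ is smooth and projective of pure dimension $c_i$, and
$$c_i+2b_i=i,\qquad c_i+b_i\le1.$$
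One has $\nu^i(L)=Q^i$, and the functors $\nu^i$ are exact on $\MQ$.
\end{lem}

\begin{proof} The weight filtration exhibits $L$ as a successive extension of $Q^0$, $Q^1[-1]$ and $Q^2[-2]$. Here $Q^0$ is the Artin motive of the lattice, $Q^1$ is the motive $h_1$ of the abelian part, and $Q^2$ is the tensor product of $\LL$ with the Artin motive of the cocharacters of the torus. As $Q^1$ is a summand of the motive of a curve, we can take $(c_i,b_i)=(0,0),(1,0),(0,1)$.

A morphism between Chow motives whose $\ell$-adic homology lies in different degrees is numerically trivial. So the differentials of $t(L)$ are numerically trivial. For the same reason, the connecting maps $\nu^i(L'')\to\nu^{i+1}(L')$ of an exact sequence $0\to L'\to L\to L''\to0$ vanish.
\end{proof}

\nd {\bf Images.}

Let $f:M\to L$ be a morphism in $\DM$, with $L\in\MQ$. A subobject $L'\subset L$ \emph{carries} $f$ if $M\to L/L'$ is numerically trivial, that is, if each $\nu^i(f)$ factors through $\nu^i(L')$. By exactness of $\nu^i$, the intersection of two such subobjects carries $f$. So there is a smallest one, which we denote by $\im(f)$.

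Let $g:L\to L_1$ be a morphism in $\MQ$. A subobject $L_1'\subset L_1$ carries $gf$ if and only if $g^{-1}(L_1')$ carries $f$, again by exactness. Hence
\begin{equation}\label{push}
\im(gf)=g(\im f).
\end{equation}

\begin{defn}\label{AM} The morphism $f:M\to L$ is \emph{maximal} if, for every $f':M\to L'$ with $L'\in\MQ$, the projection $L\oplus L'\to L$ induces an isomorphism $\im(f,f')\to\im(f)$. If a maximal $f$ exists, put $A(M)=\im(f)$.
\end{defn}

For $f$ maximal and $f'$ arbitrary, (\ref{push}) gives an epimorphism
\begin{equation}\label{can}
\im(f)\xleftarrow{\ \sim\ }\im(f,f')\longrightarrow\im(f').
\end{equation}
It is an isomorphism if $f'$ is also maximal, so $A(M)$ does not depend on $f$. If $u:M\to M_1$ is a morphism and $f_1$ is maximal for $M_1$, then (\ref{can}) with $f'=f_1u$ defines $A(u):A(M)\to\im(f_1u)\subset A(M_1)$.

\section{Extremal motives}\label{extr}

\begin{defn} Let $\cK$ be the class of successive extensions in $\DM$ of the motives
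$$M(Y)(r)[m],\qquad Y\text{ smooth and projective},\quad r,m\in\Z,\quad m\ge r.$$
A motive $M$ is \emph{extremal} if $M$ is effective or $M^*\in\cK$.
\end{defn}

The class $\cK$ is stable under extensions, and under $K\mapsto K(r)[m]$ for $m\ge r$. The dual of $M(Y)(r)[m]$ is
\begin{equation}\label{gen}
\big(M(Y)^*\otimes\LL^s\big)[-i],\qquad s=-r,\quad i=m-2r\ge s.
\end{equation}
The functor $H$ takes it to $H^{2s-i}(Y)(s)$, and $2s-i\le s$. It follows that Lemma \ref{exact} applies to $H(M)_B$ for every extremal $M$. We write $H(M)_{(*)}$ for the resulting quotient.

\nd {\bf Motives of varieties.}

\begin{lem}\label{inK} Let $(V,V')$ be a pair with $\dim V\le N$. Then $M(V,V')$ and $D_N(V,V'):=M(V,V')^*(N)[2N]$ belong to $\cK\cap\DMe$.
\end{lem}

\begin{proof} We use induction on $N$, the case $N<0$ being empty. The class $\cK\cap\DMe$ is stable under extensions and under $(r)[m]$ for $m\ge r\ge0$.

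Suppose first that $V'$ is empty. If $V$ is smooth and projective of pure dimension $e$, then $D_N(V)=M(V)\otimes\LL^{N-e}$ and the claim is clear. If $V$ is the complement of a strict normal crossings divisor in a smooth projective variety, remove the components of the divisor one at a time, and use (\ref{gysin}) and its dual
$$D_N(U)\to D_N(U-Z)\to D_{N-1}(Z)[1].$$
For general $V$, Chow's lemma and resolution of singularities give a triangle (\ref{blow}) in which $\tilde V$ is of the kind just treated and $S,\tilde S$ have dimension $<N$. Use this triangle and its dual
$$D_{N-1}(\tilde S)(1)[1]\to D_N(V)\to D_N(\tilde V)\oplus D_{N-1}(S)(1)[2].$$

For a pair, (\ref{blow}) allows us to replace $V$ by the closure of $V-V'$, so that $\dim V'<N$. Then use $M(V)\to M(V,V')\to M(V')[1]$ and its dual $D_{N-1}(V')(1)[1]\to D_N(V,V')\to D_N(V)$.
\end{proof}

\begin{cor}\label{corners} Let $\dim V\le N$.

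{\rm (a)} $M(V,V')^*(j)[n]$ is extremal for $j\ge\min(n,N)$.

{\rm (b)} $M(V,V')(1-j)[-n]$ is extremal for $j\le1+\max(0,n-N)$.
\end{cor}

\begin{proof} (a) For $j\ge N$ the motive is effective. For $j\ge n$ its dual $M(V,V')(-j)[-n]$ is in $\cK$.

(b) For $j\le1$ the motive is effective. Its dual is $D_N(V,V')(j-1-N)[n-2N]$, which is in $\cK$ for $j\le1+n-N$.
\end{proof}

\nd {\bf Numerical and homological triviality.}

\begin{prop}\label{numhom} Let $M$ be extremal and $L\in\MQ$. A morphism $f:M\to L$ is numerically trivial if and only if $H(f)=0$.
\end{prop}

\begin{proof} Let $t(L)=Q^\bullet$ be as in Lemma \ref{tL}. We first choose a representative $(P^\bullet,d)$ of $t(M)$ such that, for $i=0,1,2$, numerical and homological equivalence agree on
\begin{equation}\label{groups}
\Hom(P^i,Q^i)\quad\text{and}\quad\Hom(Q^i,P^{i+1}).
\end{equation}

If $M$ is effective, take each $P^a$ to be a summand of some $M(Y)$. The first group then consists of cycles of codimension $c_i+b_i\le1$, and the second of cycles of dimension $c_i+b_i\le1$.

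If $M^*\in\cK$, then by (\ref{gen}) we can take $P^a$ to be a sum of motives $M(Y)^*\otimes\LL^s$ with $s\le a$. One has
\begin{align*}
\Hom\big(M(Y)^*\otimes\LL^s,\ M(C_i)\otimes\LL^{b_i}\big)&=CH_{s-b_i}(Y\times C_i),\\
\Hom\big(M(C_i)\otimes\LL^{b_i},\ M(Y)^*\otimes\LL^s\big)&=CH^{s-b_i}(Y\times C_i).
\end{align*}
For the first group in (\ref{groups}), $s\le i$, so the cycles have dimension $\le c_i+b_i\le1$. For the second, $s\le i+1$, so they have codimension $\le2$. In all cases Theorem \ref{lieb} applies.

Let $f^i:P^i\to Q^i$ be the components of $t(f)$. A morphism of mixed Hodge structures vanishes if it vanishes on $Gr^W$. By (\ref{gr}), it is therefore enough to prove, for each $i$, that the following are equivalent:
\begin{itemize}
\item[(num)] in numerical motives, $f^i$ vanishes on $\Ker(d^i:P^i\to P^{i+1})$;
\item[(hom)] $H_i(f^i)$ vanishes on $\Ker H_i(d^i)$.
\end{itemize}

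Assume (num). By semisimplicity there is a morphism of Chow motives $g:P^{i+1}\to Q^i$ such that $f^i-gd^i$ is numerically trivial. This difference lies in the first group of (\ref{groups}). So $H_i(f^i)=H_i(g)H_i(d^i)$, and (hom) holds.

Assume that (num) fails. By semisimplicity there is $u:Q^i\to P^i$ such that $d^iu$ is numerically trivial and $f^iu$ is not. Since $d^iu$ lies in the second group of (\ref{groups}), $H_i(u)$ maps into $\Ker H_i(d^i)$. On the other hand $f^iu$ is not homologically trivial, and $Q^i$ has homology only in degree $i$. Hence $H_i(f^i)H_i(u)\ne0$, and (hom) fails.
\end{proof}

\nd {\bf Approximation by effective motives.}

\begin{prop}\label{approx} For $M$ extremal, there is a morphism $e:M\to E$ with $E$ effective and $H(e)$ injective.
\end{prop}

\begin{proof} We may assume $M^*\in\cK$. For $n\ge0$ large, $K=M^*(n)[n]$ is a successive extension of motives $M(Y)(r)[m]$ with $m\ge r\ge0$. Each of these is a summand of $M(Y\times\gm^r)[m-r]$.

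Regard $\DMe$ as a full subcategory of the derived category of Nisnevich sheaves with transfers, $M(X)$ being the Suslin complex $C_*\Q_{tr}(X)$ \cite[\S3.2]{V}. Then $K$ has no cohomology sheaves in positive degrees. So it has a resolution $\mathcal F=[\cdots\to\mathcal F_1\to\mathcal F_0]$ whose terms are direct sums of sheaves $\Q_{tr}(X)$ with $X$ smooth and affine, and $K\cong C_*\mathcal F$. The complex $\mathcal F$ is the filtered union of its subcomplexes $\mathcal F^\alpha$ formed from finitely many of these summands. The map
$$\varinjlim\Hom(K',C_*\mathcal F^\alpha)\to\Hom(K',C_*\mathcal F)$$
is bijective for $K'=M(X)[m]$ with $X$ smooth, because Nisnevich hypercohomology of $X$ commutes with filtered colimits. It is then bijective for all $K'\in\DMe$. Taking $K'=K$, we find that $K$ is a direct summand of the motive $K_1$ of a bounded complex
$$X_h\to\cdots\to X_1\to X_0$$
of smooth affine varieties and finite correspondences, with $X_i$ in homological degree $i$.

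The support of the differential $X_i\to X_{i-1}$ is finite over $X_i$. So it carries a closed subset of dimension $\le n$ into a closed subset of dimension $\le n$. By Corollary \ref{skel} we can choose closed subvarieties $Z_i\subset X_i$, for $i=h,\dots,0$ in turn, such that
$$\dim Z_i\le n,\qquad H_q(X_i,Z_i)=0\ \text{ for }q\le n,$$
and such that the support of the differential carries $Z_i$ into $Z_{i-1}$. The subsheaves $\Q_{tr}(Z_i)\subset\Q_{tr}(X_i)$ then form a subcomplex. Its motive $K_0$ is a successive extension of the $M(Z_i)[i]$.

The cone of $K_0\to K_1$ is a successive extension of the $M(X_i,Z_i)[i]$ with $i\ge0$, so $H_n$ vanishes on it. Thus $K_0\to K_1\to K$ is surjective on $H_n$. Dually,
$$e:M=K^*(n)[n]\longrightarrow E:=K_0^*(n)[n]$$
is injective on $H$. By Lemma \ref{inK}, each $M(Z_i)^*(n)$ is effective. Hence so is $E$.
\end{proof}

\section{Realizations of $A(M)$}\label{real}

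\begin{lem}\label{image} Let $M$ be extremal and let $f:M\to L$, with $L\in\MQ$. Then $T(\im f)$ is the image of $H(f):H(M)\to T(L)$.
\end{lem}

\begin{proof} By Proposition \ref{numhom} applied to $M\to L/L'$, a subobject $L'$ carries $f$ if and only if $T(L')$ contains the image of $H(f)$. By Lemma \ref{sub}, this image is itself of the form $T(L')$.
\end{proof}

\begin{thm}\label{motive} Every extremal motive $M$ admits a maximal morphism $f$. The assignment $M\mapsto A(M)$ is a functor on extremal motives, and $H(f)$ defines a natural epimorphism
$$\pi:H(M)\to T(A(M))$$
in $\cR$, which identifies $T(A(M))_B$ with $H(M)_{(*)}$. The functor $A$ and the components $\pi_\ell$, $\pi_{DR}$ do not depend on $\iota$.
\end{thm}

\begin{proof} Choose $e:M\to E$ as in Proposition \ref{approx}. By Theorem \ref{known}(i), $\LAlb(E)$ is the direct sum of its shifted homology objects. Let $f$ be the composite
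$$M\xrightarrow{e}E\to\LAlb(E)\to\Alb_0(E),$$
the last arrow being a projection. By Theorem \ref{known}(iii), $H(f)_B$ is the composite
$$H(M)_B\to H(M)_{(*)}\to H(E)_{(*)}.$$
The second map is injective by Lemma \ref{exact}. So Lemma \ref{image} gives $T(\im f)_B=H(M)_{(*)}$.

For any $f':M\to L'$, the map $H(f')_B$ factors through $H(M)_{(*)}$. Thus $H(f,f')$ and $H(f)$ have the same kernel, and $\im(f,f')\to\im(f)$ is an isomorphism by Lemma \ref{image}. Hence $f$ is maximal.

By Lemma \ref{image}, the morphisms (\ref{can}) commute with the surjections from $H(M)$ onto the realizations of their source and target. Since $T$ is faithful, this property determines them. So the identifications between different choices of $f$ are transitive, $A$ is a functor, and $\pi$ is natural. Finally, Definition \ref{AM} does not involve $\iota$, and $\pi_\ell$, $\pi_{DR}$ are the $\ell$-adic and de Rham realizations of any maximal morphism.
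\end{proof}

\section{The one-motives of a variety}\label{var}

In this section $k$ is any field of characteristic zero, and $(V,V')$ is a pair over $k$ with $\dim V\le N$. Suppose first that $k$ embeds in $\C$. Corollary \ref{corners} and Theorem \ref{motive} give isogeny one-motives
\begin{align*}
A&=A\big(M(V,V')^*(j)[n]\big)&&\text{for }j\ge\min(n,N),\\
L&=A\big(M(V,V')(1-j)[-n]\big)^\vee&&\text{for }j\le1+\max(0,n-N),
\end{align*}
with an epimorphism $\pi:H^n(V,V')(j)\to T(A)$ and, by duality, a monomorphism $\lambda:T(L)\to H^n(V,V')(j)$.

\begin{defn}\label{integral} The one-motive $A^{n,j}(V,V')$ is given, through Lemma \ref{lattice}, by $A$ and the lattice
$$\prod\nolimits_\ell\pi_\ell\big(H^n_{et}(\bar V,\bar V';\Z_\ell(j))\big).$$
The one-motive $L^{n,j}(V,V')$ is given by $L$ and the lattice
$$\prod\nolimits_\ell\lambda_\ell^{-1}\big(H^n_{et}(\bar V,\bar V';\Z_\ell(j))/{\rm torsion}\big).$$
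\end{defn}

These products are Galois stable. They are $\hat\Z$-lattices because, by the comparison of \'etale and singular cohomology, they are the completions of
\begin{equation}\label{betti}
\pi_B\big(H^n(V_\iota,V'_\iota;\Z(j))\big)\quad\text{and}\quad\lambda_B^{-1}\big(H^n(V_\iota,V'_\iota;\Z(j))/{\rm torsion}\big).
\end{equation}

Let $k\subset k'$ be fields which embed in $\C$. The realizations of $A^{n,j}(V,V')_{k'}$ and $A^{n,j}(V_{k'},V'_{k'})$ are quotients of $H^n(V_{k'},V'_{k'})(j)$ with the same Betti component and the same lattice. By Lemmas \ref{sub} and \ref{lattice}, there is an isomorphism between these one-motives compatible with $\pi$. It is determined by its compatibility with $\pi_\ell$. So it is independent of the embedding and transitive in $k'$. The same holds for $L^{n,j}$.

For arbitrary $k$, descend $(V,V')$ to a finitely generated subfield, apply Definition \ref{integral}, and extend scalars. By the previous paragraph, the result does not depend on the descent.

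\begin{thm}\label{main} Let $k$ be a field of characteristic zero and $(V,V')$ a pair over $k$ with $\dim V\le N$.

{\rm (a)} For $j\ge\min(n,N)$, the one-motive $A^{n,j}=A^{n,j}(V,V')$ comes with surjections
$$H^n_{et}(\bar V,\bar V';\hat\Z(j))\to\hat TA^{n,j},\qquad H^n_{DR}(V,V')(j)\to T_{DR}A^{n,j}$$
of Galois modules and of $k$-vector spaces. For every $\iota:k\hookrightarrow\C$, its Hodge realization is the largest torsion-free quotient of type $(*)$ of $H^n(V_\iota,V'_\iota;\Z(j))$.

{\rm (b)} For $j\le1+\max(0,n-N)$, the one-motive $L^{n,j}=L^{n,j}(V,V')$ comes with injections
$$\hat TL^{n,j}\to H^n_{et}(\bar V,\bar V';\hat\Z(j))/{\rm torsion},\qquad T_{DR}L^{n,j}\to H^n_{DR}(V,V')(j)$$
of Galois modules and of $k$-vector spaces. For every $\iota:k\hookrightarrow\C$, its Hodge realization is the largest substructure of type $(*)$ of $H^n(V_\iota,V'_\iota;\Z(j))/{\rm torsion}$.

These data are compatible with the comparison isomorphisms, are contravariant in $(V,V')$, and commute with extension of $k$. In particular, Conjecture {\rm\ref{conj}} holds in characteristic zero, with
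$$I=L^{n,1}(V),\qquad II_n=A^{n,n}(V),\qquad II_N=A^{n,N}(V).$$
\end{thm}

\begin{proof} Compatibility with extension of $k$ was shown above. Since pairs and their morphisms descend to finitely generated fields, we may assume that $k$ embeds in $\C$.

The maps are the components of the morphisms $\pi$ and $\lambda$ of $\cR$, so they respect the comparison isomorphisms. Their surjectivity and injectivity follow from Theorem \ref{motive} and the choice of lattices. Theorem \ref{motive} also identifies the rational Hodge realizations, for every $\iota$; in case (b) one uses that $H\mapsto H^*(1)$ preserves type $(*)$. The integral Hodge realizations are the lattices (\ref{betti}), which are the asserted quotient and substructure.

A morphism of pairs induces morphisms of isogeny one-motives by Theorem \ref{motive}. They preserve the lattices, because pull-back preserves integral cohomology.
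\end{proof}

\begin{rem} (i) For $V$ affine, $II_n$ has a short description. Choose $Z\subset V$ as in Corollary \ref{skel}. Then $A^{n,n}(V)\otimes\Q$ is the image, in the sense of Section \ref{constr}, of $M(V)^*(n)[n]$ in $\Alb_0(M(Z)^*(n)[n])$.

(ii) Cycles of codimension two do occur in $II_n$. Let $k=\bar k$, and let $V$ be the complement of a strict normal crossings divisor in a smooth projective variety $Y^{(0)}$. Let $Y^{(r)}$ be the disjoint union of the $r$-fold intersections of its components. By the weight spectral sequence, the Lefschetz $(1,1)$-theorem and Theorem \ref{lieb}, the rational cocharacter space of the torus of $A^{n,n}(V)$ is the homology of the Gysin complex
$$CH^0_{\rm num}(Y^{(n-1)})\to CH^1_{\rm num}(Y^{(n-2)})\to CH^2_{\rm num}(Y^{(n-3)}).$$

(iii) For $N=3$, every $(n,j)$ falls under (a) or (b) except $(3,2)$. For a smooth projective threefold, that case asks for the largest sub-Hodge structure of level one of $H^3$. This is the subject of an open case of the generalized Hodge conjecture.
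\end{rem}

\section{Positive characteristic}\label{charp}

In this section $k$ is algebraically closed of characteristic $p>0$, and $\ell\ne p$. We fix an isomorphism $\Q_\ell(1)\cong\Q_\ell$.

\nd {\bf The $\ell$-adic map.}

Theorem \ref{known}(i) and weight complexes remain available \cite{BK,Bo2}. Motives of singular varieties satisfy $h$-descent \cite{CD}. In particular, (\ref{blow}) holds whenever $\tilde V\to V$ is proper and a universal homeomorphism outside $S$, and $M(W/G)$ is a summand of $M(W)$ for a finite group $G$ acting on a smooth quasi-projective $W$.

Now let $H_i$ denote $\ell$-adic homology, and put $F_i(E)=T_\ell\Alb_i(E)\otimes\Q$ for $E\in\DMe$. The unit of the adjunction gives a morphism of homological functors $a:H_i\to F_i$. For $Y$ smooth and projective, one knows \cite[\S\S9, 17]{BK}:
\begin{itemize}
\item $a:H_i(Y)\to F_i(Y)$ is bijective for $i\le1$, and $F_i(Y)=0$ for $i>2$;
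\item $F_2(Y)=\Hom(NS(Y),\Q_\ell)$, and $a:H_2(Y)\to F_2(Y)$ is the transpose of the cycle class map.
\end{itemize}
The isogeny one-motive $L^n(V)=\Alb_n(M(V))^\vee$ is the analogue of the family $I$; compare Theorem \ref{known}(iii). The transpose of $a$ is a map
$$\lambda_\ell:T_\ell L^n(V)\otimes\Q\to H^n_{et}(V,\Q_\ell(1)).$$
Consider the following case of Grothendieck's standard conjecture $D$.
\begin{itemize}
\item[$D_1(m)$:] on every smooth projective $k$-variety of dimension $\le m$, numerically trivial one-cycles have zero $\ell$-adic class.
\end{itemize}
It is true for $m\le2$, by the corresponding fact for divisors.

\begin{thm}\label{ell} {\rm (i)} If $n\le2$ or $n>N$, then $\lambda_\ell$ is injective in degree $n$ for every variety of dimension $\le N$.

{\rm (ii)} If $3\le n\le N$, the following are equivalent:
\begin{itemize}
\item[(a)] $D_1(N-n+3)$ holds;
\item[(b)] $\lambda_\ell$ is injective in degree $n$ for every variety of dimension $\le N$;
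\item[(c)] $\lambda_\ell$ is injective in degree $n$ for every integral projective variety of dimension $\le N$.
\end{itemize}
\end{thm}

\begin{lem}\label{shape} If $\dim V\le N$, then $M(V)$ is a direct summand of a successive extension of motives of the following two kinds, with $Y$ smooth and projective:
$$M(Y)[q]\quad(q\ge0,\ \dim Y\le N-q),\qquad M(Y)(r)[m]\quad(r\ge1).$$
\end{lem}

\begin{proof} The class $\mathcal D_N$ of such summands is stable under extensions and contains $\mathcal D_{N-1}$ and $\mathcal D_{N-1}[1]$. By (\ref{gysin}), it contains $M(W)$ whenever $W$ is the complement of a strict normal crossings divisor in a smooth projective variety of dimension $\le N$.

Apply de Jong's theorem \cite[7.3]{dJ} to compactifications of the components of $V$. It gives a proper map $\tilde V\to V$, where $\tilde V$ is a disjoint union of finite quotients $W/G$ of such varieties. This map is a universal homeomorphism outside a closed subset $S$, with $S$ and $\tilde S$ of dimension $<N$. Now use (\ref{blow}) and induction on $N$.
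\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}] We first prove (i) and (a)$\Rightarrow$(b) together. In both cases, either $n\le2$ or $D_1(N-n+3)$ holds. It suffices to show that $a:H_n(M)\to F_n(M)$ is onto, for $M$ a successive extension as in Lemma \ref{shape}. Represent $t(M)$ by a complex $P^\bullet$ in which $P^{-q}$ is a sum of motives $M(Y)\otimes\LL^r$ with $r\ge1$ and, if $q\ge0$, of motives $M(Y)$ with $\dim Y\le N-q$.

The map $a$ induces a morphism between the spectral sequences (\ref{wss}) for $H$ and for $F$. The first degenerates at $E_2$ by weights, since all the data descend to the perfection of a finitely generated field. So it is enough to show that $a$ is onto on the $E_2$-terms contributing to degree $n$, namely
$$H^{i-n}\big(H_i(P^\bullet)\big)\to H^{i-n}\big(F_i(P^\bullet)\big).$$
This is clear for $i\ne2$.

For an effective Chow motive $P$, let $H_2^{\rm alg}(P)\subset H_2(P)$ be the $\Q_\ell$-span of the classes of the morphisms $\LL\to P$. This is a subfunctor. Since $NS(Y)\otimes\Q$ is dual to the group of one-cycles modulo numerical equivalence, the map
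\begin{equation}\label{alg}
H_2^{\rm alg}(P)\to F_2(P)
\end{equation}
is always onto, and it is bijective for $P=M(Y)$ if numerically trivial one-cycles on $Y$ have zero class. It is also bijective for $P=M(Y)\otimes\LL^r$ with $r\ge1$. Indeed, $H_2(P)$ is then detected by the morphisms $P\to\LL$, and these factor through $\LAlb(P)$.

So (\ref{alg}) is bijective for $P=P^{3-n}$. A cocycle in $F_2(P^{2-n})$ therefore lifts to a cocycle in $H_2^{\rm alg}(P^{2-n})$. This settles $i=2$.

Clearly (b)$\Rightarrow$(c). Assume (c). Let $X$ be smooth, projective and connected, with $3\le\dim X\le N-n+3$. Let $z\ne0$ be a numerically trivial one-cycle on $X$, with support $C$. Two general sections of a very ample bundle $\mathcal L$ on $X$ define a finite map $h:C\to\PP^1$ with $h^*\cO(1)=\mathcal L|_C$. Pinch $X$ along $h$ \cite[5.4]{F}. The result $V_0=X\sqcup_C\PP^1$ is an integral proper variety, and $X\to V_0$ is finite and is an isomorphism outside $\PP^1$. The bundles $\mathcal L$ and $\cO(1)$ glue to an ample bundle, so $V_0$ is projective.

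Let $\Gamma$ be a nodal cubic. Any two points of $\PP^1$ define the same morphism $\Q\to M(\PP^1)$, so $M(\Gamma)\cong M(\PP^1)\oplus\Q[1]$. Hence $M(V_0)[n-3]$ is a summand of the motive of $V_0\times\Gamma^{n-3}$, an integral projective variety of dimension $\le N$. By (c), the left arrow is onto in the following diagram, whose exact rows come from (\ref{blow}):
$$\begin{CD}
H_3(V_0)@>>>H_2(C)@>>>H_2(X)\oplus H_2(\PP^1)\\
@VVV@VVV@VVV\\
F_3(V_0)@>>>F_2(C)@>>>F_2(X)\oplus F_2(\PP^1).
\end{CD}$$
The middle arrow is bijective, because normalizing $C$ changes neither $H_2$ nor $F_2$. The class $[z]\in H_2(C)$ dies in $F_2(X)\oplus F_2(\PP^1)$, since $z$ is numerically trivial and $\deg h_*z=\mathcal L\cdot z=0$. So $[z]$ comes from $H_3(V_0)$, and it vanishes in $H_2(X)$. This proves (a).
\end{proof}

\begin{rem} The Tate conjecture for divisors implies $D_1(m)$ for all $m$. Indeed, let $z$ be a one-cycle on $Y$, of dimension $e\ge2$, and let $\eta$ be an ample class. By hard Lefschetz, $[z]=\eta^{e-2}x$ for a Tate class $x$, which then lies in $NS(Y)\otimes\Q_\ell$. If $z$ is numerically trivial, the Hodge index theorem gives $x=0$. Thus Theorem \ref{ell} replaces the hypothesis used for injectivity in \cite[Lemma 6.3]{R} by a consequence of it, and shows that this consequence is necessary.
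\end{rem}

\nd {\bf The de Rham map.}

In characteristic zero, both maps of Theorem \ref{main}(b) are injective and $L^{2,1}(\PP^2)=[\Z\to0]$. In characteristic $p$ no theory has these properties.

\begin{thm}\label{dR} Let $L$ be a contravariant functor from smooth projective surfaces over $k$ to $\mathcal M_k$, with natural maps
$$T_\ell L(V)\to H^2_{et}(V,\Z_\ell(1))/{\rm torsion},\qquad T_{DR}L(V)\to H^2_{DR}(V).$$
If the first map is always injective, then the second is zero for $V=\PP^2$.
\end{thm}

The proof uses a Godeaux--Serre surface; we include the computation.

\begin{lem}\label{GS} There are a smooth projective surface $X$ over $k$ and a $p$-torsion line bundle $\tau$ on $X$ with $c_1(\tau)\ne0$ in $H^2_{DR}(X)$.
\end{lem}

\begin{proof} Let $\mu_p$ act on the coordinates $x_0,\dots,x_5$ of $\PP^5$ with weights $(0,0,0,1,1,1)$. The action is free outside two planes. The quotient $\Sigma$ of the free locus is a smooth toric variety, with toric divisors $D_0,\dots,D_5$ and character lattice
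$$\Xi=\{a\in\Z^6:\ \textstyle\sum a_i=0,\ \ p\mid a_3+a_4+a_5\}.$$
The bundle $\tau=\cO(D_3-D_0)$ is $p$-torsion.

Embed $\PP^5/\mu_p$ in a projective space by the invariant forms of a suitable degree, and let $X$ be its intersection with three general hyperplanes. Then $X$ is a smooth connected projective surface in $\Sigma$, which meets each $D_i$ and lies in none. Its preimage in $\PP^5$ is a complete intersection surface and a $\mu_p$-torsor over $X$. Since $\cO_X$ is a summand of the direct image of the structure sheaf of this torsor,
$$H^1(X,\cO_X)=H^1(X,\cO_X(-1))=0.$$

The residue sequence of $\Sigma$ restricts to an exact sequence
$$0\to\Omega^1_\Sigma|_X\to\Xi\otimes\cO_X\to\textstyle\bigoplus_i\cO_{D_i\cap X}\to0.$$
Up to sign, the class of $\tau$ in $H^1(X,\Omega^1_\Sigma|_X)$ is the boundary of the constant section $(-1,0,0,1,0,0)$. This section is not in the image of $\Xi\otimes k$, on which $a_3+a_4+a_5=0$. So the class is nonzero. The conormal bundle of $X$ is $\cO_X(-1)^{3}$, whose $H^1$ vanishes, so the class remains nonzero in $H^1(X,\Omega^1_X)$. Thus $c_1(\tau)\ne0$ in $\mathbb H^2(X,\Omega_X^{\ge1})$. This group injects into $H^2_{DR}(X)$, because $H^1(X,\cO_X)=0$.
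\end{proof}

\begin{proof}[Proof of Theorem \ref{dR}] Take $X$ and $\tau$ as in Lemma \ref{GS}, and $\mathcal L$ such that $\mathcal L$ and $\mathcal L\otimes\tau$ are very ample. Three general sections of each give morphisms $f,g:X\to\PP^2$. They induce the same map on $H^2_{et}/{\rm torsion}$, so $T_\ell L(f)=T_\ell L(g)$. As $T_\ell$ is faithful, $L(f)=L(g)$. Hence $g^*-f^*$ kills the image of $T_{DR}L(\PP^2)$ in the line $H^2_{DR}(\PP^2)$. But $g^*-f^*$ sends $c_1(\cO(1))$ to $c_1(\tau)\ne0$. So this image is zero.
\end{proof}

\section{Applications and related results}\label{appl}

\nd {\bf Related work.}

For effective $M$, the proof of Theorem \ref{motive} gives $A(M)=\Alb_0(M)$. So the cases $j\ge N$ of Theorem \ref{main}(a) and $j\le1$ of Theorem \ref{main}(b) restate results of \cite{R,BRS,BK,Vo1}. The new cases are $n\le j<N$ in (a) and $1<j\le n-N+1$ in (b).

Filtering a complex of affine varieties by skeleta is Nori's method; see \cite{HM}. Ayoub and Barbieri-Viale \cite{AB} use a related reduction of dimension for Nori motives, and construct an Albanese functor on effective Nori motives. Descent through torsion points, as in Lemma \ref{sub}, is used for algebraic intermediate Jacobians by Achter, Casalaina-Martin and Vial \cite{ACV}. Lemma \ref{exact} is standard; compare \cite[\S14]{BK}. In characteristic $p$, the degrees $1$ and $2N-1$ are studied by Mannisto \cite{Ma}.

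\nd {\bf Algebraicity of extension classes.}

Let $(V,V')$ be a pair over $k$ with $\dim V\le N$, and let $\iota:\bar k\hookrightarrow\C$ be an embedding.

\begin{cor} Suppose that $j\ge\min(n,N)$ or $j\le1+\max(0,n-N)$. Every subquotient of type $(*)$ of the mixed Hodge structure $H^n(V_\iota,V'_\iota;\Q(j))$ comes from an isogeny one-motive over $\bar k$. In particular, if such a subquotient is an extension of $\Q$ by $\Q(1)$, its class in $\C^*\otimes\Q$ lies in $\iota(\bar k)^*\otimes\Q$.
\end{cor}

\begin{proof} By Lemma \ref{exact} or its dual, it is a subquotient of the Hodge realization of $A^{n,j}$ or $L^{n,j}$. As in the proof of Lemma \ref{sub}, the subobjects of these one-motives over $\C$ are defined over $\bar k$.
\end{proof}

\begin{cor} Put $b=\min(n,N)$. If the extension
$$0\to Gr^W_{2b-1}\to H^n(V_\iota,V'_\iota;\Q)/W_{2b-2}\to Gr^W_{2b}\to0$$
of mixed Hodge structures splits for one $\iota$, then it splits for all $\iota$. In that case the corresponding extension of $\ell$-adic Galois representations splits for every $\ell$.
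\end{cor}

\begin{proof} After a twist by $b$, these extensions are the realizations of the quotient $[B\xrightarrow{u}J]$ of $A^{n,b}$ by its torus. By \cite[10.1.3]{D}, the Hodge realization at $\iota$ splits if and only if $u(B)$ is torsion. This condition does not involve $\iota$, and it splits the isogeny one-motive over $k$.
\end{proof}

\end{document}
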